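\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\D{\mathbb{D}}
\def\S{\mathbb{S}}
\def\cQ{\mathcal{Q}}
\def\cU{\mathcal{U}}
\def\cC{\mathcal{C}}
\def\eps{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\CLE}{CLE}

\begin{document}

\title{The fractal dimension of dilute loop $O(n)$ planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study graph distances in random quadrangulations weighted by the rigid loop $O(n)$ model at its dilute critical point, for $n\in(0,2)$. These maps are conjectured to converge to the $\gamma$-Liouville quantum gravity (LQG) disk, where $\gamma\in(\sqrt{8/3},2)$ and $n=-2\cos(4\pi/\gamma^2)$. We prove that their fractal dimension is the Hausdorff dimension $d_\gamma$ of the $\gamma$-LQG metric: a map of perimeter $p$ has diameter $p^{2/d_\gamma+o(1)}$, and the ball of radius $r$ around a typical vertex has $r^{d_\gamma+o(1)}$ vertices. This identifies the distance exponent in a conjecture of Holden and Lehmkuehler and shows that the dimension is strictly larger than $4$. No mating-of-trees bijection is known for these maps. We instead compare a peeling process with the continuum exploration of Miller, Sheffield and Werner over a bounded range of scales, and iterate. The main step is an exponential tail bound for the extent of small metric balls, which rules out shortcuts along the loops and through the gasket.
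\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Random planar maps weighted by a critical model of statistical mechanics are expected to converge to Liouville quantum gravity (LQG) surfaces, with a parameter $\gamma\in(0,2)$ that depends on the model. These surfaces carry a random metric \cite{DDDF,GM} whose Hausdorff dimension is a deterministic number $d_\gamma$ \cite{GP}. The function $\gamma\mapsto d_\gamma$ is strictly increasing and equals $4$ at $\gamma=\sqrt{8/3}$ \cite{DG}. A central prediction of the subject is that graph distances in the maps are governed by this same number.

Outside the universality class of uniform maps, the prediction has been confirmed for maps that a mating-of-trees bijection encodes by a two-dimensional walk. Gwynne, Holden and Sun \cite{GHS} and Ding and Gwynne \cite{DG} identified the volume growth exponent for several such families. The recent preprint \cite{OAI} establishes convergence of the metric itself for critical FK maps and for maps weighted by spanning trees.

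The loop $O(n)$ model at its dilute critical point is the basic example for which no such bijection is known. In \cite[Conjecture 2.1]{HL}, Holden and Lehmkuehler predict that such a map of perimeter $p$, with distances divided by $p^{2/d(\kappa)}$, converges to an LQG disk decorated by a simple conformal loop ensemble (CLE). They add that $d(\kappa)$ should equal $d_\gamma$. In this paper we determine the exponent and confirm this value. We introduce the model in Section \ref{sec:model} and state the result in Section \ref{sec:results}.

\subsection{Motivation and parameters}\label{sec:model}

We work with rigid loops on quadrangulations, the version of the model whose phase diagram was established in \cite{BBG,Budd}.

\begin{defn}
Fix $n\in(0,2)$ and set
\[
a=2+\tfrac1\pi\arccos(n/2)\in(2,\tfrac52),\qquad \kappa=\gamma^2=\frac4{a-1},\qquad \theta=\frac2{d_\gamma},\qquad \alpha=a-\tfrac12 .
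\]
\end{defn}

For even $p\ge0$, let $\cQ_p$ be the set of loop decorated maps of the following kind. The map is planar and rooted. Its root face has degree $p$ and need not be simple, and all other faces are quadrangles. The loops are disjoint cycles of the dual map that avoid the root face and cross each quadrangle they visit from one side to the opposite side. Such a map has weight
\[
g^{\#\text{unvisited quadrangles}}\;h^{\#\text{visited quadrangles}}\;n^{\#\text{loops}} .
\]
Let $Z_p$ be the total weight of $\cQ_p$, with $Z_0=1$. Throughout the paper $(g,h)$ is the dilute critical point. By \cite{BBG,Budd} it satisfies
\begin{equation}\label{eq:w}
w(p):=h^{p/2}Z_p\sim \mathrm{const}\cdot p^{-a}\qquad\text{as }p\to\infty .
\end{equation}
Let $Q_p$ be sampled from $\cQ_p$ proportionally to its weight. We write $d$ for its graph distance, which uses all edges, and $\#Q_p$ for its number of vertices. By \cite{Budd,ADH},
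\begin{equation}\label{eq:vol}
V(p):=\E(\#Q_p)\asymp (1+p)^2,\qquad \#Q_p/V(p)\to W\ \text{ in law},
\end{equation}
where $W>0$ almost surely and $\E(W)=1$.

\subsection{Main results on distances and volume growth}\label{sec:results}

\begin{thm}\label{thm:main}
Let $n\in(0,2)$, and let $v$ and $v'$ be independent uniform vertices of $Q_p$. The following limits hold in probability as $p\to\infty$.
\begin{enumerate}[(i)]
\item We have
\[
\frac{\log\diam(Q_p)}{\log p}\to\frac2{d_\gamma}\qquad\text{and}\qquad\frac{\log d(v,v')}{\log p}\to\frac2{d_\gamma}.
\]
\item For each $s\in(0,2/d_\gamma]$ and $r=p^s$, the ball $B(v,r)$ satisfies
\[
\frac{\log\#B(v,r)}{\log r}\to d_\gamma .
\]
\end{enumerate}
\end{thm}

By \eqref{eq:vol}, the diameter is thus $(\#Q_p)^{1/d_\gamma+o(1)}$. Since $\gamma>\sqrt{8/3}$, the dimension is strictly larger than $4$ and varies with $n$. The value $4$, proposed for all critical $O(n)$ models in \cite{Dup}, therefore does not describe the graph distance of these maps.

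\begin{remark}
The conjecture of \cite{HL} is stated for triangulations, with the comment that it has analogues for other maps. Theorem \ref{thm:main} proves the value of the exponent in the dilute case of the analogue for rigid quadrangulations. We do not prove that the rescaled maps converge. We also do not treat the dense phase: the inequality $a>2$, which reflects that the limiting loops are simple, is needed to start our induction.
\end{remark}

\subsection{Relationships with earlier work}

Several parts of the geometry of $Q_p$ were known before. The lengths of the nested loops converge to a multiplicative cascade \cite{CCM}, and the volume converges \cite{ADH}. The gasket, which is the part of the map outside all loops, has dimension $2\alpha$ for its own graph distance \cite{LGM}, and the scaling limit of such maps with large faces was identified in \cite{CMR}. Budd \cite{Budd} computed a first passage distance on the dual map in which loops are traversed for free. None of these distances is the graph distance of $Q_p$, whose geodesics take shortcuts through loops of all sizes. FK maps correspond to fully packed loops and to non-simple CLE, so the dilute point is not covered by \cite{OAI}.

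Our continuum input is the exploration of an LQG disk by a continuum percolation interface (CPI), due to Miller, Sheffield and Werner \cite{MSW17,MSW22} and developed further in \cite{HL}. Several other ideas are borrowed. Comparing a map with LQG through the adjacency of small cells is the strategy of \cite{GHS}. Deducing a discrete exponent from a scaling limit by iterating over a fixed ratio of scales is familiar from percolation \cite{SW}. The tree of explorations in Section \ref{sec:lower} is a version of Hammersley's argument for exponential decay \cite{Ham}. Lemma \ref{lem:gasket} adapts the ball volume estimates of \cite{LG,CMR}, and identity \eqref{eq:ricochet} is a form of the ricocheted walk of \cite{Budd}. The principle that Markovian explorations are roundish appears in \cite{CM}.

\subsection{Outline}

Over a bounded range of scales, a peeling exploration of the map is close to the CPI exploration of LQG. Both cut the surface into pieces of relative boundary length about $\eps$. In the continuum it takes about $\eps^{-\theta}$ adjacent pieces to cross the surface, and we turn this fact into a recursion for distances.

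For the upper bound it suffices to walk along the boundaries of the pieces. The lower bound is harder, because a geodesic may follow a loop, the gasket or the exploration path, and statistics around a typical vertex say nothing about these sets. We show that if short paths rarely travel far along a single loop, then the ends of every short path are enclosed by a few boundary arcs, up to an exponentially small probability. We then locate these arcs among the pieces using the gasket distance, which is well understood.

Section \ref{sec:peeling} contains the discrete estimates and Section \ref{sec:continuum} the continuum ones. The two explorations are compared in Section \ref{sec:compare}. The upper and lower bounds are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and Theorem \ref{thm:main} is deduced in Section \ref{sec:final}.

\medskip
{\bf Notation.} Constants $c,C>0$ may change from line to line, and depend only on $n$ and on fixed exponents such as $\eta$. We write $f\asymp f'$ if $cf\le f'\le Cf$. Perimeters of maps are always even.

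\section{Peeling loop decorated maps}\label{sec:peeling}

In this section we define the discrete exploration, and we prove the estimates on it that do not involve LQG.

\subsection{The peeling process}

The root face of a map in $\cQ_p$ is bounded by a cyclic sequence of $p$ corners and $p$ \emph{boundary edges}. A vertex can carry several corners, and a bridge counts as two boundary edges. An \emph{arc} is a sequence of consecutive boundary edges together with their corners, and its length is the number of these edges. When we speak of distances we identify a corner with its vertex. An edge crossed by a loop is a \emph{rung}. The connected components left after deleting all rungs are the \emph{gaskets}, and $d_G$ denotes the graph distance inside a gasket.

To \emph{peel} a boundary edge of $Q_p$ is to delete it. One of three things happens.
\begin{enumerate}[(P1)]
\item The edge borders an unvisited quadrangle, and the new perimeter is $p+2$. This has probability $gh^{-1}w(p+2)/w(p)$.
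\item The edge borders a quadrangle visited by a loop of length $m$. We then also delete the $m$ rungs of the loop. This leaves an outer component of perimeter $p+m-2$ and an inner component of perimeter $m$. The probability is $nh\,w(m)w(p+m-2)/w(p)$. The two ends of a rung lie in corners which we say \emph{face} each other.
\item The edge is a bridge whose other side is a prescribed boundary edge, called the \emph{landing edge}. Two components remain, of perimeters $m$ and $p-m-2$. The probability is $h\,w(m)w(p-m-2)/w(p)$.
\end{enumerate}
A component of perimeter $0$ is a single vertex. The inner component in (P2), or the component of smaller perimeter in (P3), is said to be \emph{split off}. The \emph{jump} of a step is the change of perimeter when we follow the other component.

An \emph{exploration} is a sequence of peeling steps in which we may also \emph{discard} components, that is, reveal them entirely and remove them. All choices depend only on what has been revealed and on independent randomness. Since the weights factorize, at any stopping time the remaining components are conditionally independent and distributed as $Q_{p'}$, where $p'$ is their perimeter \cite{Budd}. They are vertex-disjoint subgraphs of the original map. A \emph{Markov arc} is an arc of such a component, chosen in terms of what has been revealed.

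As $p\to\infty$, the law of the jump converges to the probability measure
\[
\nu(m-2)=nh\,w(m)+gh^{-1}1_{m=4}\quad(m\ge2),\qquad \nu(-m-2)=2h\,w(m)\quad(m\ge0).
\]
This measure is centered, because the outer gasket is a critical Boltzmann map and $a>2$ \cite{Budd,Cur}. Let $\P^\infty$ be the law under which the steps are independent with these limiting probabilities.

\begin{lemma}\label{lem:walk}
Let $k\ge1$. Explore one or two components of perimeter at least $10k$, never entering a split off component. Stop at a time $T$ that is no later than the first time a perimeter has changed by $2k$ or more.
\begin{enumerate}[(i)]
\item At each step, a component of given perimeter $m\le4k$ is split off with conditional probability $\asymp w(m)$. A jump of modulus at least $2k$ has conditional probability $\asymp k^{1-a}$.
\item A history whose jumps all have modulus less than $2k$ has probability comparable to its probability under $\P^\infty$.
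\item If $Y$ is the change of one of the perimeters, then $\P(|Y_T|\ge k)\le Ck^{1-a}\E(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertions (i) and (ii) follow from (P1)--(P3) and \eqref{eq:w}. The ratio in (ii) is the product over the components of $w(p+Y)/w(p)$. For (iii), take a smooth $\chi\ge0$ with $\chi(0)=0$ and $\chi=1$ outside $(-1,1)$. Since $\nu$ is centered, each conditional expected increment of $\chi(Y/k)$ under $\P^\infty$ is at most
\[
C\sum_j\nu(j)\min(j^2/k^2,|j|/k)\le Ck^{1-a}.
\]
So (iii) holds under $\P^\infty$. By (ii) we have $\E(T)\asymp\E^\infty(T)$. By (i) and (ii), the probability in (iii) is at most $C\P^\infty(|Y_T|\ge k)+Ck^{1-a}\E(T)$.
\end{proof}

\subsection{Pieces and their traces}\label{sec:pieces}

Consider a component of perimeter at least $10k$ and a corner, called the \emph{tip}. At each step a fair coin decides whether we peel the boundary edge to the left or to the right of the tip. We continue in the component that is not split off, and the tip stays at the place of the deletion. Let $L$ and $R$ be the cumulative changes of the boundary length on the two sides of the tip. We stop at the first step $\tau$ with $\max(|L|,|R|)\ge k$. The components split off before step $\tau$ are discarded. The one or two components present after step $\tau$ are rooted at the place of that step. Those of perimeter less than $10k$ are discarded, and the others are \emph{retained}. We call this procedure a \emph{piece at scale $k$}. A loop found at step $\tau$ is called \emph{terminal}.

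By symmetry $L$ and $R$ are centered under $\P^\infty$, so Lemma \ref{lem:walk}(iii) holds for them with the same proof. Together with part (i) this gives
\begin{equation}\label{eq:tau}
\E(\tau)\asymp k^{a-1}.
\end{equation}

The \emph{window} of the piece is the arc of length $4k$ centered at the initial tip. Before step $\tau$ the boundary outside the window is untouched. The arc that has replaced the window by then is the \emph{top}, and it has length less than $6k$. Step $\tau$ cuts the top into at most three arcs, and we count the corners at the ends of the last deleted edge as part of it. The \emph{trace} of the piece consists of
\begin{itemize}
\item the window and the top,
\item the landing edge of step $\tau$, or the root of the inner component of the terminal loop,
\item the boundaries of the components discarded after step $\tau$.
\end{itemize}
It is a connected union of a bounded number of Markov arcs of length at most $10k$, each belonging to the start or to the end of the piece. Corners outside the trace are carried over unchanged, and a terminal loop adds new corners that face each other in pairs.

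The \emph{exploration at scale $k$} performs a piece from the root of each retained component until none is left. The \emph{parent} of a piece is the piece that produced its component. We will often explore the sphere $\S_p$, which consists of two independent copies of $Q_p$ joined by a ring of $p$ quadrangles. This ring is the \emph{equator}. We treat it as a loop that has already been revealed, and its vertices are the \emph{equator vertices}.

Two pieces are \emph{adjacent} in either of two cases:
\begin{itemize}
\item a corner of the trace of one is carried over unchanged until it enters the trace of the other;
\item they are the first pieces whose traces contain two facing corners of the equator or of a terminal loop.
\end{itemize}
For a vertex $v$, let $\Pi(v)$ be the set of pieces that discard $v$ or whose trace has a corner at $v$. For a set of vertices $S$, let $\Pi(S)=\bigcup_{v\in S}\Pi(v)$.

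\begin{lemma}\label{lem:Pi}
Let $S$ be a connected set of vertices.
\begin{enumerate}[(i)]
\item The set $\Pi(S)$ is connected for adjacency.
\item If $S$ lies in one gasket and $\#\Pi(S)>1$, then the trace of each piece in $\Pi(S)$ has a corner on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $B\in\Pi(v)$ does not discard $v$. Then $v$ carries a corner of the trace of $B$ in a retained component. The next piece whose trace contains this corner is adjacent to $B$ and lies in $\Pi(v)$. As $v$ is discarded exactly once, $\Pi(v)$ is connected.

Now consider an edge $vv'$. If it is a rung of the equator or of a terminal loop, its ends lie in facing corners, so some piece of $\Pi(v)$ is equal or adjacent to some piece of $\Pi(v')$. Any other edge is deleted or discarded during a piece, which then belongs to both sets. This proves (i).

If $B\in\Pi(v)$ and its trace has no corner at $v$, then $B$ discards $v$, and $v$ carried no corner before $B$. Hence $\Pi(v)=\{B\}$, and $B\in\Pi(v')$ for each neighbor $v'$ of $v$ in its gasket. Propagating this along $S$ gives (ii).
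\end{proof}

\subsection{Diameters of arcs}

Let $\rho$ be either $d$ or $d_G$. Let $u_\rho(j)$ be the least integer $u\ge1$ such that $\P(\rho(x,y)\le u)\ge1/2$ for all $p\le j$ and all pairs of corners $x,y$ of $Q_p$. A bound on these medians gives exponential tails, whatever the perimeter.

\begin{lemma}\label{lem:arcs}
Let $A,\beta>0$ and suppose that $u_\rho(j')\le A(j')^\beta$ for $1\le j'\le20j$. For any $p$ and any arc $I$ of $Q_p$ of length at most $j$,
\[
\P\big(\diam_\rho(I)>tAj^\beta\big)\le Ce^{-ct}\qquad\text{for }t\ge0,
\]
where $c$ and $C$ do not depend on $A$.
\end{lemma}

\begin{proof}
Let $x,y$ be the ends of $I$ and let $u=u_\rho(20j)$. We first show that
\begin{equation}\label{eq:once}
\P(\rho(x,y)\le u)\ge c .
\end{equation}
For $p\le20j$ this is the definition of $u$. Otherwise, run a piece at scale $j$ from the corner at distance $2j$ to the left of $I$. By (P3) and \eqref{eq:tau}, with probability at least $c$ it ends with a bridge that splits off a component of perimeter in $[5j,7j]$ to the right of the tip. This component has $I$ on its boundary, and \eqref{eq:once} follows by the Markov property.

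Next, reveal the $\rho$-ball of radius $u$ around $x$. To do so, peel a boundary edge at a corner known to be within distance $u$ of $x$ for as long as there is one, and discard nothing. Let $x'$ be the far end of the last edge of $I$ that has been deleted. Then $\rho(x,x')\le u+1$. If $\rho(x,y)\le u$, then $x'=y$. If $x'\ne y$, then the part of $I$ from $x'$ to $y$ is a Markov arc of length less than $j$, and we repeat the procedure inside its component. By \eqref{eq:once}, each round is the last one with conditional probability at least $c$. Hence
\[
\P(\rho(x,y)>2tu)\le Ce^{-ct}.
\]
Apply this bound to the dyadic subarcs of $I$, with $t+Ci$ in place of $t$ in generation $i$, and sum over the generations.
\end{proof}

\subsection{Volume of balls in the gasket}

\begin{lemma}\label{lem:gasket}
Let $G$ be the gasket of $Q_p$ that contains the boundary.
\begin{enumerate}[(i)]
\item With probability at least $1/2$ we have $\#G\ge cp^\alpha$ and $\diam_{d_G}(G)\le C\sqrt p$.
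\item For all large integers $s$ and all $t\ge1$, the probability that some $d_G$-ball of radius $s$ has more than $ts^{2\alpha}$ vertices is at most $C(1+p/s^2)^{\alpha+1}e^{-ct}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $G$ is a critical bipartite Boltzmann map with large faces of the type studied in \cite{LGM}, and $\E(\#G)\asymp p^\alpha$; see \cite{BBG,Cur}. Let $\P_\bullet$ be its law biased by $\#G$, and let $v_\bullet$ be a uniform vertex. By \cite{BDG}, under $\P_\bullet$ the other vertices are the labelled vertices of $p/2$ independent copies of a labelled Galton--Watson tree. The root labels are read off a uniform bridge with $p$ steps $\pm1$. The distance of a vertex to $v_\bullet$ is its label minus the minimal label, plus one. The subtree above a labelled vertex is again a copy of the tree, with shifted labels.

Let $\Theta$ be the number of labelled vertices in one copy. Then $\P(\Theta\ge j)\asymp j^{-1/\alpha}$. By \cite[Theorem 1]{LGM}, the first $j$ labels in an infinite sequence of copies with root label $0$, divided by $j^{1/(2\alpha)}$, converge to a non-trivial symmetric continuous process. About $s^2$ copies contain about $s^{2\alpha}$ vertices. It follows that, for some $C_1$ and all large $s$, a single copy satisfies
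\begin{align}
\P(\text{some label is}<-s)&\le Cs^{-2},\label{eq:lab1}\\
\P(\text{one of the first $C_1s^{2\alpha}$ labels is}<-3s)&\ge cs^{-2}.\label{eq:lab2}
\end{align}

Under $\P_\bullet$, the variable $\diam_{d_G}(G)/\sqrt p$ is tight and $p^\alpha/\#G$ is bounded in $L^2$. Since $d\P/d\P_\bullet=\E(\#G)/\#G$, the Cauchy--Schwarz inequality gives (i).

For (ii), fix a level $x$ and reveal the trees as follows. If some revealed vertex whose children are still unknown has its label in $[x,x+2s]$, perform a \emph{trial}: reveal the children of the first $C_1s^{2\alpha}$ vertices of its subtree. Otherwise reveal the children of a single vertex. The number $Y$ of vertices treated in a trial has mean at most $Cs^{2\alpha-2}$. By \eqref{eq:lab2}, for a small enough $\lambda>0$,
\[
\E\big(e^{\lambda Y/s^{2\alpha}};\text{ the trial finds no label}<x\big)\le1+C\lambda s^{-2}-cs^{-2}\le1 .
\]
Every vertex with label in $[x,x+2s]$ is treated in a trial. So the probability that there are at least $ts^{2\alpha}$ such vertices and no label below $x$ is at most $e^{-\lambda t}$.

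Sum this over $x\in\{0,-s,\dots,-Ms\}$ with $M=\lceil e^{\lambda t/2}\rceil$. By \eqref{eq:lab1} and the second moment of the minimum of the bridge, the minimal label is below $-Ms$ with probability at most $Cp/(Ms)^2$. Hence
\[
\P_\bullet\big(\#B_G(v_\bullet,s)>ts^{2\alpha}\big)\le C(1+p/s^2)e^{-ct}.
\]
If a ball of radius $s$ has more than $ts^{2\alpha}$ vertices, then each of them is the center of a ball of radius $2s$ with at least as many vertices. Markov's inequality for the number of such centers gives (ii).
\end{proof}

By Lemma \ref{lem:gasket}(i), Lemma \ref{lem:arcs} applies to $d_G$ with $\beta=1/2$. So each Markov arc $I$ of length at most $Ck$ satisfies
\begin{equation}\label{eq:chem}
\P\big(\diam_{d_G}(I)>\sqrt k\log^2K\big)\le Ce^{-c\log^2K}\qquad\text{for all }K\ge2.
\end{equation}
We can now show that few pieces come close to any given place.

\begin{lemma}\label{lem:few}
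Fix $\eta\in(0,1)$ and run the exploration at scale $k$ on $\S_{10Kk}$. The expected number of pieces is at most $CK^2$. With probability tending to $1$ as $k\to\infty$ and then $K\to\infty$, every connected subset $S$ of a gasket with $\diam_{d_G}(S)\le\sqrt k\log^2K$ satisfies $\#\Pi(S)\le K^{2\eta}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:walk}(i), \eqref{eq:vol} and \eqref{eq:tau}, each piece discards at least $ck^2$ vertices in conditional expectation. The sphere has $O(K^2k^2)$ vertices in expectation, which gives the first claim. Also by \eqref{eq:vol}, the probability that a component of perimeter larger than $K^2k$ appears is $O(K^{-2})$. We may therefore assume that there are at most $K^3$ pieces and no such component.

Let $k'=\lfloor kK^{-\eta}\rfloor$. A \emph{marker} is a component split off at a bridge, of perimeter in $[k',2k']$, whose outer gasket satisfies the two bounds of Lemma \ref{lem:gasket}(i). Each step produces a marker with conditional probability at least $c(k')^{1-a}$. Apply Lemma \ref{lem:walk}(iii) to $L$ and $R$, stopped at the first marker. It shows that a piece has no marker with conditional probability at most $CK^{-\eta}$.

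Let $m=\lceil5/\eta\rceil$. Each piece has at most two children. So with high probability there is no chain of $m$ successive descendants none of which has a marker.

The tip at the time of the first marker of a piece is joined to the end of the window by a Markov arc of length at most $3k$. By \eqref{eq:chem} and a union bound, with high probability all these arcs and all arcs of the traces have $d_G$-diameter at most $\sqrt k\log^2K$. Put $s=\lceil\sqrt k\log^3K\rceil$. By Lemma \ref{lem:gasket}(ii), with high probability every ball of radius $s$ has at most $s^{2\alpha}\log^2K$ vertices, in each gasket where a piece is performed.

Now let $S$ lie in the gasket $G$ and suppose that $\#\Pi(S)>1$. By Lemma \ref{lem:Pi}(ii), each piece in $\Pi(S)$ has a trace that meets $S$. All of them are performed in $G$, except possibly the piece that found the loop around $G$. The pieces performed in $G$ form a binary tree. Outside its first $m$ generations, each piece of $\Pi(S)$ has a marker or has an ancestor with a marker at most $m$ generations earlier. For large $K$, the outer gasket of the first such marker lies within $d_G$-distance $s$ of a fixed vertex of $S$. Markers are disjoint, and each serves at most $2^{m+1}$ pieces. Hence
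\[
\#\Pi(S)\le C2^m\Big(1+\frac{s^{2\alpha}\log^2K}{(k')^\alpha}\Big)\le K^{2\eta}
\]
for large $K$, since $\alpha<2$.
\end{proof}

\section{Background on CLE and LQG}\label{sec:continuum}

In this section we state the continuum results that we use, and we derive an estimate for boundary arcs.

\subsection{LQG disks and the LQG metric}

We use the $\gamma$-LQG disk of \cite[Definitions 5.3 and 5.7]{HL}, rooted at a point sampled from its boundary length measure. We write $D$ for the LQG metric \cite{DDDF,GM}. It is a length metric that is locally determined by the field and covariant under conformal maps \cite{GMcov}. Adding a constant $c$ to the field multiplies it by $e^{\xi c}$, where $\xi=\gamma/d_\gamma$. So multiplying the boundary length by $x$ multiplies areas by $x^2$ and distances by $x^\theta$. The area of the disk has finite mean \cite{AG}. We need two further results.

First, by \cite[Theorem 1.1]{AFS} and local absolute continuity, for each $\eta>0$ almost surely
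\begin{equation}\label{eq:AFS}
\text{$D$-balls of small radius $r$ centered in a compact subset of the open disk have area}\le r^{d_\gamma-\eta}.
\end{equation}

Second, weld two independent LQG disks of boundary length $1$ according to boundary length, matching their roots. By \cite{AHS}, the result is an LQG sphere decorated by a simple SLE loop of length $1$. We denote it by $\S$ and call the loop its equator. The metric $D$ of $\S$ induces the topology of the sphere, and its internal metric in each disk is the metric of that disk. In particular,
\begin{equation}\label{eq:Delta}
\Delta:=\inf\{D(x,y):x,y\text{ on the equator, at least $1/10$ apart along it}\}>0\quad\text{a.s.}
\end{equation}

\begin{lemma}\label{lem:contarc}
Consider an LQG disk of boundary length $1$. For all $\eta,A>0$ and $\lambda\ge1$, the following holds with probability $1-O(\lambda^{-A})$. For each $\delta\in[1/\lambda,1]$, the ends of any boundary arc of length at most $\delta$ are joined through the open disk by a path of $D$-length at most $\delta^\theta\lambda^\eta$. Moreover, almost surely each boundary point is joined to the interior by a path of finite length.
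\end{lemma}

\begin{proof}
The disk is described in $\D$ by the field $\phi=\phi^0+\psi$ plus a normalizing constant. Here $\phi^0$ is a free boundary Gaussian free field and $\psi=-\gamma\sum_{j=1}^3\log|\cdot-w_j|$ for three boundary points $w_j$. The law is biased by a negative power of the boundary length of $\phi$. This density has all moments \cite{RV}, so we may ignore it. Let $\ell$ be the normalized boundary length measure and let $Q=\gamma/2+2/\gamma$.

For a dyadic boundary arc $J$ of Euclidean length $|J|$, let $W_J$ be a Whitney region next to $J$. Let $\Gamma_J\subset W_J$ be a union of a bounded number of almost shortest crossings of rectangles of size comparable to $|J|$. We arrange the rectangles so that $\Gamma_J$ is connected, and so that it meets $\Gamma_{J'}$ whenever $J$ and $J'$ touch and $|J'|/|J|\in\{\frac12,1,2\}$. Let $\phi_J$ be the average of the field over a circle of radius comparable to $|J|$ in $W_J$. We claim that
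\[
\frac{\len(\Gamma_J)}{|J|^{\xi Q}e^{\xi\phi_J}}\qquad\text{and}\qquad\frac{|J|^{\gamma Q/2}e^{\gamma\phi_J/2}}{\ell(J)}
\]
have moments of all orders, bounded uniformly in $J$. Neither ratio depends on the additive constant.

For the whole-plane field, the claim on the first ratio is \cite[Proposition 3.1]{DFGPS}. It transfers to $\phi$, which differs from that field by a harmonic function whose oscillation on $W_J$ has Gaussian tails uniformly in $J$. The claim on the second ratio follows from the negative moments of multiplicative chaos \cite{RV} and from $\inf_J\psi\ge\sup_{W_J}\psi-C$. Since $\theta\gamma/2=\xi$, we conclude that $\len(\Gamma_J)/\ell(J)^\theta$ has uniformly bounded moments of all orders.

The measure $\ell$ is H\"older continuous, with a constant that has a polynomial tail. So there are $c>0$ and $C=C(A)$ such that, for each $\eta'>0$, with probability $1-O(\lambda^{-A})$,
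\[
\len(\Gamma_J)\le(\lambda/|J|)^{\eta'}\ell(J)^\theta\quad\text{and}\quad\ell(J)\le\lambda^C|J|^c\qquad\text{for all }J .
\]
Given an open arc of length at most $\delta$, take the maximal dyadic arcs whose triple is contained in it. There are boundedly many in each generation, and their sets $\Gamma_J$ contain a path between the two ends. Its length is at most
\[
C\sum_{i\ge0}(2^i\lambda)^{\eta'}\min(\delta,\lambda^C2^{-ci})^\theta,
\]
which is at most $\delta^\theta\lambda^\eta$ for small $\eta'$ and large $\lambda$. The dyadic arcs containing a given point yield the last assertion in the same way.
\end{proof}

\subsection{Exploring CLE decorated LQG disks}

Decorate an LQG disk of boundary length $x$ with an independent nested $\CLE_\kappa$. Run a symmetric CPI from the root towards the point opposite to it in boundary length. Let $L_t$ and $R_t$ be the lengths of the two boundary arcs of the unexplored domain between the tip and the target. Positive jumps of $L$ and $R$ occur when a loop is discovered, and negative jumps when a domain is cut off. We use the following results of \cite{MSW17,MSW22}; see also \cite[Proposition 3.1 and Theorem 5.9]{HL}.

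\begin{thm}[\cite{MSW22}]\label{thm:msw}
Up to a linear time change, the law of $(L,R)$ is that of two independent $(a-1)$-stable processes with L\'evy density $\frac n2s^{-a}$ for $s>0$ and $|s|^{-a}$ for $s<0$, killed on leaving the quadrant and weighted by $((L_t+R_t)/x)^{-a}$. Given $(L,R)$ up to a stopping time, the insides of the discovered loops, the domains cut off and the unexplored domain are independent LQG disks with the indicated boundary lengths. They are rooted at the tip at the relevant time and carry independent CLEs.
\end{thm}

A \emph{piece at scale $\eps$}, in a disk with $x\ge10\eps$, is this CPI stopped at the first time $\tau$ with $\max(|L-L_0|,|R-R_0|)\ge\eps$. Almost surely $\tau$ is a jump time, and the size of the jump has no atoms. We define the window, the top, the trace, adjacency and the exploration at scale $\eps$ as in Section \ref{sec:pieces}. Corners are replaced by \emph{positions}, that is, by length coordinates on the boundary of a component, and arcs are closed. We write $T(B)$ for the image of the trace of $B$ in the surface.

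The endpoints of each CPI depend on the field only through its boundary values, and $\tau$ is one of countably many jump times. So \cite{GMcov} applies, and the internal metric of each component is the metric of the corresponding LQG disk.

\section{Comparing the two explorations}\label{sec:compare}

We explore $\S$ or one of its disks at scale $\eps$. We allow the exploration to be preceded by at most two pieces at a fixed larger scale $\delta$, started at prescribed positions. On the discrete side we explore $\S_N$ or $Q_N$ in the same way, with scales and positions multiplied by $N+o(N)$.

\begin{lemma}\label{lem:cont}
Fix $\eta>0$. With probability tending to $1$ as $\eps\to0$, the continuum exploration has the following properties.
\begin{enumerate}[(i)]
\item There are at most $\eps^{-3}$ pieces.
\item Each trace at scale $\eps$ has $D$-diameter at most $\eps^{\theta-\eta}$.
\item Each $D$-ball of radius $\eps^\theta$ centered in a fixed compact subset of an open disk meets at most $\eps^{-(d_\gamma+4)\eta}$ traces.
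\end{enumerate}
\end{lemma}

\begin{proof}
We follow the proof of Lemma \ref{lem:few}, with area in place of the number of vertices. Lemma \ref{lem:walk}(i) and (iii) hold for the process of Theorem \ref{thm:msw}, with the same proofs. Each piece therefore discards an area of at least $c\eps^2$ in conditional expectation. So the expected number of pieces is $O(\eps^{-2})$, which gives (i). Likewise, with high probability no component has boundary length larger than $1/\eps$.

A trace is a connected union of a bounded number of arcs of length at most $10\eps$ on the boundaries of LQG disks. Rescale each disk to boundary length $1$ and apply Lemma \ref{lem:contarc} with $\lambda=\eps^{-2}$ and with $\eta/3$ in place of $\eta$. A union bound gives (ii).

For (iii), let $\eps'=\eps^{1+\eta}$. Call a domain cut off by a piece a marker if its boundary length is in $[\eps',2\eps']$ and its ball of radius $C(\eps')^\theta$ around the root has area at least $c(\eps')^2$. By the last assertion of Lemma \ref{lem:contarc}, the second condition has probability at least $1/2$ for suitable constants. As before, there is a fixed $m$ such that, with high probability, each piece outside the first $m$ generations has a marker or has an ancestor with a marker at most $m$ generations earlier. By (ii), and by the same bound for the arc from the root of the marker to the end of its window, the ball in the marker lies within distance $C\eps^{\theta-\eta}$ of the trace of the piece. These balls are disjoint. So (iii) follows from \eqref{eq:AFS} and $\theta d_\gamma=2$.
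\end{proof}

The \emph{data} of a piece are the increments of $L$ and $R$ before the last step, together with the type, the side and the size of that step. They determine how the boundary of each new component is assembled from the old boundary, the top and the terminal loop. The \emph{enlarged trace} of a discrete piece at scale $k$ is its trace with all arcs extended by $k$ at both ends.

\begin{lemma}\label{lem:couple}
Fix the scales. The explorations can be coupled so that, almost surely, for large $N$ they have the same genealogy of pieces and the rescaled data converge. For large $N$ the following then holds.
\begin{enumerate}[(i)]
\item If two discrete pieces $B,B'$ are adjacent, then $T(B)\cap T(B')\neq\emptyset$. If their traces contain equator corners at least $N/10$ apart, then $T(B)$ and $T(B')$ contain equator points at least $1/10$ apart.
\item If two continuum pieces are adjacent, then their enlarged discrete traces are at graph distance at most $1$.
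\end{enumerate}
\end{lemma}

\begin{proof}
Under $\P^\infty$, the walk $(L,R)$ of a piece is centered. Each coordinate has positive jumps with probabilities asymptotic to $\frac12nh\,w(m)$ and negative jumps with probabilities asymptotic to $h\,w(m)$. No step makes both coordinates jump by more than $1$. So the rescaled walk converges to the pair of stable processes in Theorem \ref{thm:msw}.

The true law of the stopped walk has density $w(p+L_\tau+R_\tau)/w(p)$ with respect to $\P^\infty$, on the event that a final bridge splits off the smaller part. This density is bounded, and it converges by \eqref{eq:w}. In the limit, a bridge lands at distance $s$ to the left of the tip at rate $s^{-a}(X-s)^{-a}X^a$, where $X$ is the current perimeter. Theorem \ref{thm:msw} gives the same rate on both sides of the target. So the data of one piece converge in law to those of the continuum piece.

The continuum exploration is almost surely finite. Almost surely no boundary length equals a discarding threshold, and no landing point is a prescribed starting position. By the Markov property the data of all pieces converge jointly, and we apply Skorokhod's theorem.

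For (i), suppose that $B$ and $B'$ are adjacent for infinitely many $N$. Along a subsequence, the coordinates of the corners that witness this converge in each successive component. The limits lie in the closed traces of $B$ and $B'$. They represent one point of the surface, because carrying over a position or passing to the facing position does not move the point. There are finitely many pairs of pieces, so the first claim follows. The second claim is proved in the same way.

For (ii), a position that witnesses adjacency is at positive distance from the traces of the intermediate pieces. The corresponding corner is therefore carried over in the same way for large $N$. It lies within $o(N)$ boundary edges of both discrete traces, possibly after crossing one rung.
\end{proof}

\begin{lemma}\label{lem:top}
Let $\Gamma$ be a path in one of the open disks. The continuum pieces whose traces meet $\Gamma$ form a connected set for adjacency.
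\end{lemma}

\begin{proof}
We view each component through its uniformizing map, which extends continuously to the boundary. In this picture a piece touches the boundary only in its window and at its landing position. A terminal loop is simple, avoids the boundary, and meets the rest of the piece only at its root. This has two consequences.

First, if $T(B)$ contains a boundary point of the component of $B$, then that point is represented by a position of this component in the trace of $B$. Second, let $O(B)$ be the set of points of the component that lie neither in $T(B)$ nor in the closure of a retained component. Then $O(B)$ is open and its boundary is contained in $T(B)$.

The closed sets $T(B)\cup O(B)$ cover the disk, and each $O(B)$ is disjoint from the other ones. So the traces that meet $\Gamma$ are connected through intersections at points of $\Gamma$. It remains to show that the pieces whose traces contain a given interior point $z$ are connected for adjacency.

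Let $B_0$ be the last piece whose open component contains $z$. If $B\ne B_0$ and $z\in T(B)$, then $z$ lies on the boundary of the component of $B$. Take a position in the trace of $B$ that represents $z$ and follow it backwards. Either it comes from the trace of an earlier piece, which is then adjacent to $B$ and contains $z$, or it was created on a terminal loop. In the second case the loop is that of $B_0$.

If $z$ is not on this loop, repeating the argument leads to $B_0$. If $z$ is the root of the loop, its positions belong to the trace of $B_0$, and the same is true. Otherwise $z$ is represented by just two new positions, which face each other. The first pieces whose traces contain them are equal or adjacent, and every other piece is connected to one of them.
\end{proof}

\section{The upper bound for boundary distances}\label{sec:upper}

\begin{prop}\label{prop:upper}
For each $\beta>\theta$ there is a constant $C$ such that $u_d(j)\le Cj^\beta$ for all $j\ge1$.
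\end{prop}

\begin{proof}
Suppose not, and let $N\to\infty$ along the record values of $A_N=u_d(N)/N^\beta$. Then $u_d(j)\le A_Nj^\beta$ for $j\le N$. At a record we have $u_d(N)>u_d(N-1)$. So there are corners $x,y$ of $Q_N$ with
\[
\P\big(d(x,y)\le A_NN^\beta-1\big)<1/2 .
\]
Along a subsequence, their rescaled boundary distance converges. We will show that, for large $N$,
\begin{equation}\label{eq:goal}
\P\big(d(x,y)\le A_NN^\beta/2\big)\ge3/4,
\end{equation}
which is a contradiction.

Lemma \ref{lem:arcs} applies with $A=A_N$ to all Markov arcs of length at most $N/20$. Choose $\delta$ so small that an enlarged trace at scale $\delta N$, or an arc of length $3\delta N$, has diameter at most $A_NN^\beta/8$ with probability at least $0.99$. If the limiting distance of $x$ and $y$ is less than $3\delta$, then \eqref{eq:goal} holds.

Otherwise perform a piece $B_1$ at scale $\delta$ from $x$. If $y$ lies on its trace, the bound on that trace suffices. If not, perform a piece $B_2$ at scale $\delta$ from $y$. Then explore the retained components at a scale $\eps$ to be chosen, and use the coupling of Lemma \ref{lem:couple}.

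In the continuum, the open sets $O(B_1)$ and $O(B_2)$ are non-empty and do not depend on $\eps$. Join them by a path $\Gamma$ of finite $D$-length in the open disk. It meets $T(B_1)$ and $T(B_2)$, and it is covered by $\len(\Gamma)\eps^{-\theta}+1$ balls of radius $\eps^\theta$ centered on it. Choose $\eta$ with $(d_\gamma+5)\eta<\beta-\theta$. By Lemmas \ref{lem:cont}(iii) and \ref{lem:top}, with probability tending to $1$ as $\eps\to0$, the pieces $B_1$ and $B_2$ are joined by a chain of at most $\eps^{-\theta-(d_\gamma+5)\eta}$ adjacent pieces.

By Lemmas \ref{lem:arcs} and \ref{lem:cont}(i), with high probability all enlarged discrete traces at scale $\eps N$ have diameter at most $A_N(\eps N)^\beta\log^2(1/\eps)$. Lemma \ref{lem:couple}(ii) then gives, for large $N$,
\[
d(x,y)\le A_NN^\beta\Big(\frac14+3\eps^{\beta-\theta-(d_\gamma+5)\eta}\log^2(1/\eps)\Big).
\]
Taking $\eps$ small proves \eqref{eq:goal}.
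\end{proof}

\section{The lower bound}\label{sec:lower}

The induction in this section concerns a single event. For integers $k,r\ge1$, let $\cC(k,r)$ be the event that $\S_{10k}$ has two equator corners that are at least $k$ apart along the equator and at graph distance at most $r$. The path may cross the equator any number of times. We first show that if $\cC(k,r)$ is unlikely, then paths of length $r$ are confined to scale $k$ everywhere in a large map.

\subsection{Probes}

Fix $k$ and $r$. A \emph{state} is a stage of an exploration of $\S_N$ at which all remaining components have perimeter at least $10k$. A quadrangle of the equator or of a revealed loop is \emph{exposed} if its two edges that are not rungs both still belong to components. A rung is \emph{open} if all quadrangles within $5k$ of it along its loop are exposed.

The \emph{unexplored graph} $\cU$ is the union of the components and the open rungs. It is a subgraph of $\S_N$ that decreases during the exploration, and initially it is all of $\S_N$. A \emph{site} is an arc of length $k$ of a component, and its window is the concentric arc of length $3k$.

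Suppose that an open rung ends at a corner of this window. Then the whole window runs along exposed quadrangles of one loop, and it faces a second window in a different component. If no open rung ends there, we attach an independent auxiliary copy of $Q_{10k}$ along the window by a row of quadrangles, and treat it as external randomness. In both cases we have two components, and two windows joined by rungs.

The \emph{probe} of the site is the following exploration of these two components. A corner is \emph{reached} if it is known to be within distance $r$ of the site, by a path that uses rungs between the windows and edges deleted or discarded during the probe. As long as there is a reached corner, we peel a boundary edge next to it, chosen by a fixed rule that does not look at the perimeters. The arcs that replace the windows are again called tops. A step is \emph{irregular} if its landing edge is outside the top, or if afterwards a perimeter differs from its initial value by at least $k$. After any other step we discard the split off component.

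The probe \emph{fails}, and stops, at an irregular step or when an end corner of a window is reached. It \emph{succeeds} if it runs out of reached corners first. At the end we discard the components of perimeter less than $10k$, so that we are in a state again.

\begin{lemma}\label{lem:probe}
If the probe succeeds, it discards every vertex that is joined to the site by a path in $\cU$ of length at most $r$. In any state, the conditional probability that it fails is at most $C_1\P(\cC(k,r))$, where $C_1$ depends only on $n$.
\end{lemma}

\begin{proof}
Suppose that the probe succeeds. By induction on the distance, every vertex within distance $r$ of the site, in the graph formed by the two components and the rungs between the windows, has been discarded in a split off component. Indeed, all edges at such a discarded vertex are known, and a neighbor that was not discarded would carry a reached corner. These vertices had no corner outside the windows, so every open rung at one of them joins the two windows. The first claim follows.

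Let $T$ be the duration of the probe. A jump of modulus at least $2k$ always causes failure, and such a jump has probability $\asymp k^{1-a}\E(T)$. By Lemma \ref{lem:walk}(ii), the probability of failing without such a jump, and the value of $\E(T)$, depend on the two initial perimeters only up to constant factors. So we may assume that the state is the initial state of $\S_{10k}$.

If an end corner of a window is reached, or if a bridge lands outside the top, then some equator corner at least $k$ away from the whole site is within distance $r$ of the site. So $\cC(k,r)$ occurs. By (P3), each step lands outside the top with conditional probability at least $ck^{1-a}$. Hence
\[
k^{1-a}\E(T)\le C\P(\cC(k,r)).
\]
By Lemma \ref{lem:walk}(iii), this also bounds the probability of failing through a change of perimeter.
\end{proof}

\subsection{Trees of probes}

A \emph{move} is a probe or a piece at scale $k$. We say that a vertex set $S$ \emph{encloses} a vertex $v$ if every path from $v$ to an equator vertex meets $S$.

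\begin{lemma}\label{lem:move}
There is a constant $C_0$ with the following property. Let a move change $\cU$ into $\cU'$. Then there is a family of at most $C_0$ Markov arcs of length at most $k$, whose union $S$ is connected, such that:
\begin{enumerate}[(i)]
\item $S$ contains the windows of the move;
\item each vertex of $\cU'$ that lies on a window, or is incident to an edge of $\cU\setminus\cU'$, lies on an arc of the family that is a site of the new state;
\item $S$ encloses each vertex discarded by the move.
\end{enumerate}
\end{lemma}

\begin{proof}
We ignore the auxiliary component, if there is one. Consider the moment after the last step and before the final discarding. Let $S_1$ consist of the windows, the tops, and the arcs that extend $12k$ in both directions from the ends of the tops, from the corners at the ends of the last deleted edge, and from the root of the inner component of a loop found at the last step. This set is connected and is covered by a bounded number of arcs of length $k$. It contains the boundaries of the components discarded at the end.

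Let $S_2$ be the set of corners that face $S_1$ across a rung that was open before the move. The open rungs on one site belong to a single exposed stretch of one loop. So $S_2$ is covered by a bounded number of sites of the old state, each adjacent to $S_1$. Outside the windows, each of these splits into a bounded number of arcs at the end of the move. We take all these arcs, extended to sites where they lie in retained components. Then (i) holds.

For (ii), a surviving vertex on a window has a corner on a top. The same is true of a surviving end of a deleted gasket edge, or of a rung of a loop whose inner component was discarded before the end. If a rung of a loop found at the last step is not open, then it is within $5k+1$ of that step along the loop, or the loop has length less than $10k$. So its ends lie in $S_1$. Finally, suppose that an old rung ceases to be open. Then a quadrangle within $5k$ of it has lost an edge, and the stretch between them was exposed. The lost boundary edge lay in a window, was the landing edge, or belonged to a component discarded at the end. So one end of the rung lies in $S_1$ and the other in $S_2$.

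For (iii), a discarded vertex outside $S$ carried no corner before the move. It is therefore not an equator vertex, and all its edges belonged to its component. Each of its neighbors is discarded by the move, or lies in $S$ by (ii). So a path starting at such a vertex meets $S$ before it meets any vertex not discarded by the move, and before it meets the equator.
\end{proof}

Set $q_0=1/(2C_0C_1)$. Given a state and a site, we build the \emph{tree of probes} as follows. Its root is the probe of the site. A successful probe has no children. The children of a failed probe are the probes of the sites in Lemma \ref{lem:move}(ii), each started from the state at the end of the failed probe. Siblings are thus alternative continuations, and each branch of the tree is an exploration.

\begin{lemma}\label{lem:tree}
Suppose that $\P(\cC(k,r))\le q_0$. The conditional expected number of probes at depth $i$ in the tree is at most $2^{-i}$. Every vertex $v$ joined to the site by a path in $\cU$ of length at most $r$ is discarded by a probe of the tree. The arcs of Lemma \ref{lem:move} along the branch leading to this probe have a connected union, which contains the site and encloses $v$.
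\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:probe} and the choice of $q_0$. Let $P$ be the path. If the first probe does not discard $v$, then it fails, by Lemma \ref{lem:probe}. In that case, follow $P$ backwards from $v$ until the next edge is missing from the new unexplored graph, or until $P$ ends on the site. By Lemma \ref{lem:move}(ii), we obtain a path of length at most $r$ in the new unexplored graph from the site of a child to $v$. We repeat the argument with this child. The tree is almost surely finite, so $v$ is eventually discarded. The last claim follows from Lemma \ref{lem:move}(i) and (iii).
\end{proof}

\subsection{Passing to a larger scale}

We need an elementary fact about graphs.

\begin{lemma}\label{lem:chain}
Let $x=v_0,v_1,\dots,v_M=y$ be vertices, where $x$ and $y$ are equator vertices. For each $i$, let $S_i$ be a connected set that encloses $v_{i-1}$ and $v_i$. Then $x$ and $y$ lie in the same connected component of $\bigcup_iS_i$.
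\end{lemma}

\begin{proof}
We have $x\in S_1$. Let $X$ be the component of $x$ in $\bigcup_iS_i$, and suppose that $y\notin X$. Let $Y$ be the component of $y$ in the complement of $X$. The complement of $Y$ is connected. Choose $i$ with $v_{i-1}\notin Y$ and $v_i\in Y$. Since $v_i$ is joined to $y$ inside $Y$, the set $S_i$ meets $Y$. It is then disjoint from $X$, and hence contained in $Y$. But $v_{i-1}$ is joined to $x$ outside $Y$, so $S_i$ does not enclose it. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:step}
Let $\eta_0\in(0,\theta)$. For each large enough integer $K$ there is $k_0$ such that, for all $k\ge k_0$ and $r\ge1$,
\[
\P(\cC(k,r))\le q_0\quad\Longrightarrow\quad\P\big(\cC(Kk,\lfloor K^{\theta-\eta_0}\rfloor r)\big)\le q_0 .
\]
\end{prop}

\begin{proof}
Let $\eta=\eta_0/5$, $N=10Kk$ and $\eps=k/N$. Run the exploration at scale $k$ on $\S_N$, coupled with the exploration of $\S$ at scale $\eps$. After each piece, consider the trees of probes of the sites in Lemma \ref{lem:move}(ii). These trees play no role in the exploration itself. By Lemmas \ref{lem:few} and \ref{lem:tree}, the expected total number of pieces and probes is $O(K^2)$.

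The following events have probability tending to $1$ as $k\to\infty$ and then $K\to\infty$, uniformly in $r$.
\begin{enumerate}[(a)]
\item All trees have depth at most $\log^2K$, by Lemma \ref{lem:tree}.
\item Each arc $I$ attached by Lemma \ref{lem:move} to a piece or a probe satisfies $\#\Pi(I)\le K^{2\eta}$, by \eqref{eq:chem} and Lemma \ref{lem:few}.
\item The conclusions of Lemma \ref{lem:couple}(i) hold.
\item All continuum traces have $D$-diameter at most $\eps^{\theta-\eta}$, and $\Delta\ge\eps^\eta$, by Lemma \ref{lem:cont}(ii) and \eqref{eq:Delta}.
\end{enumerate}
It suffices to show that, for large $K$, these events exclude $\cC(Kk,\lfloor K^{\theta-\eta_0}\rfloor r)$.

Let $P$ be any path of length at most $r$ in $\S_N$. The unexplored graph decreases from $\S_N$ to the empty graph. Consider the first piece after which it does not contain $P$, and let $v$ be an endpoint of $P$. If this piece discards $v$, then $v$ is enclosed by the arcs of the piece. Otherwise, follow $P$ from $v$ until the first edge that is missing from the new unexplored graph. By Lemma \ref{lem:move}(ii), this gives a path in the new unexplored graph from one of the sites of the piece to $v$, and Lemma \ref{lem:tree} applies. By (a), both endpoints of $P$ are therefore enclosed by a connected union of at most $C\log^2K$ arcs, each satisfying (b).

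Now suppose that two equator corners $x,y$, at least $N/10$ apart, are joined by a path of length at most $\lfloor K^{\theta-\eta_0}\rfloor r$. Cut it into at most $K^{\theta-\eta_0}$ paths of length at most $r$. By the previous paragraph and Lemma \ref{lem:chain}, there is a connected set $S$ containing $x$ and $y$ with
\[
\#\Pi(S)\le CK^{\theta-\eta_0+2\eta}\log^2K=CK^{\theta-3\eta}\log^2K .
\]
By Lemma \ref{lem:Pi}(i), this bounds the length of a chain of adjacent pieces from one whose trace contains $x$ to one whose trace contains $y$. By (c), consecutive continuum traces in this chain intersect, and the chain joins two equator points at least $1/10$ apart. By (d), it has at least $\eps^{2\eta-\theta}\ge K^{\theta-2\eta}$ pieces. For large $K$ this is a contradiction.
\end{proof}

It remains to start the induction. This is where we use $a>2$.

\begin{lemma}\label{lem:base}
We have $\P(\cC(k,1))\to0$ as $k\to\infty$.
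\end{lemma}

\begin{proof}
Let $p=10k$. Take two corners of $Q_p$ that split its boundary into arcs of lengths $j$ and $p-j$, both at least $k/3$. Cutting at the common vertex shows that they lie at the same vertex with probability at most $Z_jZ_{p-j}/Z_p$. An inner edge between two boundary vertices is not a rung. Cutting along it shows that the corners are joined by such an edge with probability at most $Z_{j+1}Z_{p-j+1}/Z_p$. Both bounds are $O(k^{-a})$, and there are $O(k^2)$ pairs of corners. So with probability $1-O(k^{2-a})$ neither disk has such a pair.

If $\cC(k,1)$ is realized by a boundary edge or by a rung of the equator, then one end of this edge carries two corners at least $(k-1)/2$ apart. So this case is excluded as well.
\end{proof}

\begin{prop}\label{prop:lower}
For each $\eta>0$, the expected number of vertices of $Q_p$ within distance $p^{\theta-\eta}$ of the boundary is $o(p^2)$.
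\end{prop}

\begin{proof}
Choose $\eta_0$ small, and $K$ and $k_0$ large. Lemma \ref{lem:base} and Proposition \ref{prop:step} give
\[
\P\big(\cC(K^ik_0,\lfloor K^{\theta-\eta_0}\rfloor^i)\big)\le q_0\qquad\text{for all }i\ge0 .
\]
So for large $p$ there are $k\le p^{1-\eta_0}$ and $r\ge p^{\theta-\eta}$ with $\P(\cC(k,r))\le q_0$.

View $Q_p$ as one half of $\S_p$, and cover its boundary by $O(p/k)$ sites. By Lemma \ref{lem:tree}, each vertex within distance $r$ of the boundary is discarded by a probe in the tree of one of these sites. Each tree has at most two probes in expectation. A probe has expected duration $O(k^{a-1})$ by Lemma \ref{lem:walk}(i). So the expected number of vertices it discards is at most
\[
Ck^{a-1}\sum_{m\le4k}w(m)V(m)+Ck^2\le Ck^2 .
\]
The total is $O(pk)=o(p^2)$.
\end{proof}

\section{Diameter and volume growth: Proof of Theorem \ref{thm:main}}\label{sec:final}

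We first extend the upper bound from the boundary to all vertices.

\begin{prop}\label{prop:diam}
For each $\eta>0$, we have $\diam(Q_p)\le p^{\theta+\eta}$ with probability tending to $1$.
\end{prop}

\begin{proof}
Peel one edge of a component of perimeter $j>0$, and add up $1/w$ over the resulting components. By (P1)--(P3), the expectation is
\begin{equation}\label{eq:ricochet}
\frac{\nu([0,\infty))+\nu([-j,-2])+\frac n2\nu((-\infty,-j-2])}{w(j)}\le\frac{1-cj^{1-a}}{w(j)} .
\end{equation}
The first term comes from the outer component in (P1) and (P2), the second from bridges, and the third from the inner component of a loop. So the sum of $1/w$ over all components is a supermartingale in any exploration. In particular, with high probability no perimeter ever exceeds $p^{1+\eta}$.

Explore $Q_p$ in generations, discarding nothing. In a component of perimeter $j\ge10$, perform a piece at scale $\lfloor j/10\rfloor$. If $0<j<10$, perform a single step. All components split off or left at the end are the children of the component. By \eqref{eq:ricochet} and \eqref{eq:tau}, the expected sum of $1/w$ over the children is at most $(1-c)/w(j)$. Hence, with high probability, only single vertices remain after $C\log p$ generations.

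The number of steps is at most the number of edges, which is at most $p^3$ with high probability. Apply Proposition \ref{prop:upper}, Lemma \ref{lem:arcs} and a union bound over the steps. With high probability, every component that ever appears has a boundary of diameter at most $p^{(1+\eta)(\theta+\eta)}\log^2p$.

Before the last step of a piece, the current component still has a corner of the initial one. So the boundary of each child is within this diameter, plus one, of the boundary of its parent. Summing over the generations proves the claim, since $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\P^\bullet_p$ be the law of $Q_p$ biased by $\#Q_p$, together with a uniform vertex $v$. By \eqref{eq:vol}, this law and the unbiased one are mutually contiguous, so we may work under $\P^\bullet_p$. Fix $\eta>0$. By \eqref{eq:vol} and Propositions \ref{prop:lower} and \ref{prop:diam}, with $\P^\bullet_m$-probability tending to $1$ as $m\to\infty$,
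\begin{equation}\label{eq:three}
m^{2-\eta}\le\#Q_m\le m^{2+\eta},\qquad\diam(Q_m)\le m^{\theta+\eta},\qquad d(v,\partial Q_m)>m^{\theta-\eta}.
\end{equation}

Let $k=p^\sigma$ with $\sigma\in(0,1)$. Peel the components of perimeter larger than $k$ until none is left. Let $H$ be the remaining component that contains $v$, and let $m\le k$ be its perimeter. Given $m$, the pair $(H,v)$ has law $\P_m^\bullet$.

Under the unbiased law, each step creates a component of given perimeter $m'\le k/4$ with conditional probability $\asymp w(m')$. Moreover $\sum_{m'\le j}w(m')V(m')\asymp j^{3-a}$. Compare $j=k^{1-\eta}$ with $j=k/4$, and use that the expected total volume of the components is $V(p)$. This gives
\[
\P_p^\bullet(m\le k^{1-\eta})\le Ck^{-\eta(3-a)}\to0 .
\]

We now apply \eqref{eq:three} to $H$. A path from $v$ that leaves $H$ has to visit the boundary of $H$. So with high probability
\[
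B\big(v,k^{(1-\eta)(\theta-\eta)}\big)\subset H\subset B\big(v,k^{\theta+\eta}\big)\qquad\text{and}\qquad k^{(1-\eta)(2-\eta)}\le\#H\le k^{2+\eta}.
\]
Since $\eta$ and $\sigma$ are arbitrary and $2/\theta=d_\gamma$, this proves (ii) for $s<\theta$. The case $s=\theta$ follows by monotonicity and \eqref{eq:vol}.

By (ii) and \eqref{eq:vol}, the ball $B(v,p^{\theta-\eta})$ contains a vanishing fraction of the vertices. Hence $d(v,v')>p^{\theta-\eta}$ with high probability. Together with Proposition \ref{prop:diam}, this proves (i).
\end{proof}

\begin{thebibliography}{DFGPS}

\bibitem[ADH]{ADH} E.~A\"id\'ekon, W.~Da Silva and X.~Hu. The scaling limit of the volume of loop-$O(n)$ quadrangulations. arXiv:2402.04827.

\bibitem[AFS]{AFS} M.~Ang, H.~Falconet and X.~Sun. Volume of metric balls in Liouville quantum gravity. \emph{Electron. J. Probab.} 25, 2020.

\bibitem[AG]{AG} M.~Ang and E.~Gwynne. Liouville quantum gravity surfaces with boundary as matings of trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

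\bibitem[AHS]{AHS} M.~Ang, N.~Holden and X.~Sun. The SLE loop via conformal welding of quantum disks. \emph{Electron. J. Probab.} 28, 2023.

\bibitem[BBG]{BBG} G.~Borot, J.~Bouttier and E.~Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. \emph{J. Phys. A} 45, 2012.

\bibitem[BDG]{BDG} J.~Bouttier, P.~Di Francesco and E.~Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.} 11, 2004.

\bibitem[Bud]{Budd} T.~Budd. The peeling process on random planar maps coupled to an $O(n)$ loop model (with an appendix by L.~Chen). arXiv:1809.02012.

\bibitem[CCM]{CCM} L.~Chen, N.~Curien and P.~Maillard. The perimeter cascade in critical Boltzmann quadrangulations decorated by an $O(n)$ loop model. \emph{Ann. Inst. Henri Poincar\'e D} 7, 2020.

\bibitem[Cur]{Cur} N.~Curien. \emph{Peeling random planar maps}. Lecture Notes in Mathematics 2335, Springer, 2023.

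\bibitem[CM]{CM} N.~Curien and C.~Marzouk. Markovian explorations of random planar maps are roundish. \emph{Bull. Soc. Math. France} 148, 2020.

\bibitem[CMR]{CMR} N.~Curien, G.~Miermont and A.~Riera. The scaling limit of planar maps with large faces. arXiv:2501.18566.

\bibitem[DDDF]{DDDF} J.~Ding, J.~Dub\'edat, A.~Dunlap and H.~Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 132, 2020.

\bibitem[DG]{DG} J.~Ding and E.~Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374, 2020.

\bibitem[DFGPS]{DFGPS} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer and X.~Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem[Dup]{Dup} B.~Duplantier. The Hausdorff dimension of two-dimensional quantum gravity. arXiv:1108.3327.

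\bibitem[GHS]{GHS} E.~Gwynne, N.~Holden and X.~Sun. A mating-of-trees approach for graph distances in random planar maps. \emph{Probab. Theory Related Fields} 177, 2020.

\bibitem[GM1]{GM} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.

\bibitem[GM2]{GMcov} E.~Gwynne and J.~Miller. Conformal covariance of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem[GP]{GP} E.~Gwynne and J.~Pfeffer. KPZ formulas for the Liouville quantum gravity metric. \emph{Trans. Amer. Math. Soc.} 375, 2022.

\bibitem[Ham]{Ham} J.~M.~Hammersley. Percolation processes: lower bounds for the critical probability. \emph{Ann. Math. Statist.} 28, 1957.

\bibitem[HL]{HL} N.~Holden and M.~Lehmkuehler. Liouville quantum gravity weighted by conformal loop ensemble nesting statistics. arXiv:2204.09905.

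\bibitem[LG]{LG} J.-F.~Le Gall. Geodesics in large planar maps and in the Brownian map. \emph{Acta Math.} 205, 2010.

\bibitem[LGM]{LGM} J.-F.~Le Gall and G.~Miermont. Scaling limits of random planar maps with large faces. \emph{Ann. Probab.} 39, 2011.

\bibitem[MSW1]{MSW17} J.~Miller, S.~Sheffield and W.~Werner. CLE percolations. \emph{Forum Math. Pi} 5, 2017.

\bibitem[MSW2]{MSW22} J.~Miller, S.~Sheffield and W.~Werner. Simple conformal loop ensembles on Liouville quantum gravity. \emph{Ann. Probab.} 50, 2022.

\bibitem[OAI]{OAI} OpenAI. Metric-measure limits of subcritical FK and spanning-tree planar maps. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[RV]{RV} R.~Rhodes and V.~Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11, 2014.

\bibitem[SW]{SW} S.~Smirnov and W.~Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8, 2001.

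\end{thebibliography}

\end{document}
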